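\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,esint}
\usepackage{geometry}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Gram}{\mathsf{G}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
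\newcommand{\RV}{\mathrm{RV}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tH}{\widetilde{H}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Ricci curvature and quadratic volume growth]{Complete manifolds with nonnegative Ricci curvature and at most quadratic volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete noncompact manifold with $\Ric\ge 0$. We show that if $\vol B_r(p)=O(r^2)$, then $\pi_1(M)$ is finitely generated and virtually abelian. If $\vol B_r(p)=o(r^2)$ and the Ricci curvature is positive somewhere, then $\pi_1(M)$ is finite. The exponent $2$ is optimal in both statements. This improves theorems of Navarro, Pan, and Zhu, which require sublinear diameter growth and slow relative volume growth, and it answers their questions on subquadratic growth. We also prove that the order of volume growth bounds the rectifiable dimension of asymptotic cones.
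\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

We study how volume growth restricts the fundamental group of an open (complete and noncompact) manifold $M$ with $\Ric\ge0$. In the closed case, the Cheeger--Gromoll theorem \cite{CG} gives a complete picture: the fundamental group is virtually $\Z^k$, and the universal cover splits off $\R^k$. In the open case, finitely generated subgroups of $\pi_1(M)$ are virtually nilpotent \cite{Mil,Gro}, but each part of that picture can fail. The group can be infinite when $\Ric>0$ \cite{Nab}, it need not be virtually abelian \cite{Wei}, and it need not be finitely generated \cite{BNS,WY}.

None of these failures occurs when the volume growth is linear, the least possible rate. In that case Sormani \cite{Sor} proved finite generation, Navarro--Pan--Zhu \cite{NPZ1} proved virtual abelianness, and Huang--Huang \cite{HH} proved that the universal cover splits. It was asked in \cite[Question 1.4]{NPZ1} whether the condition $\vol B_r(p)=o(r^{1+\delta})$, with $\delta<1$, already implies that $\pi_1(M)$ is finitely generated, is virtually abelian, and is finite when $\Ric>0$.

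To our knowledge, the best results in this direction are those of \cite{NPZ2}. They are stated in terms of the relative volume growth function
$$\RV(s)=\limsup_{r\to\infty}\frac{\vol B_{rs}(p)}{\vol B_r(p)},$$
and they assume sublinear diameter growth, that is, $\operatorname{diam}\partial B_r(p)=o(r)$. Under this assumption:\\
(1) \cite[Theorem A]{NPZ2} if $\RV(s)=o(s^2)$, then $\pi_1(M)$ is virtually abelian;\\
(2) \cite[Theorem B]{NPZ2} if $\RV(s)=o(s^{1+\delta})$ for some $\delta\in(0,1)$ and $\Ric>0$ at a point, then $\pi_1(M)$ is finite.

Our main results need no diameter assumption, use absolute volume growth, and reach the optimal exponent.

\begin{mainthm}\label{main:abel}
Let $M^n$ be an open manifold with $\Ric\ge0$ and
$$\limsup_{r\to\infty}\frac{\vol B_r(p)}{r^2}<\infty.$$
Then $\pi_1(M)$ is finitely generated, and it has a finite index subgroup isomorphic to $\Z^k$ for some $0\le k\le n-1$.
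\end{mainthm}

\begin{mainthm}\label{main:finite}
Let $M^n$ be an open manifold with $\Ric\ge0$ and
$$\lim_{r\to\infty}\frac{\vol B_r(p)}{r^2}=0.$$
(1) Either $M$ has sublinear diameter growth, or $M$ is isometric to $\R\times K$ with $K$ closed.\\
(2) The universal cover of $M$ splits off $\R^k$ isometrically, where $k$ is as in Theorem \ref{main:abel}. In particular, if $\Ric>0$ at one point, then $\pi_1(M)$ is finite.
\end{mainthm}

\begin{rem}
Both theorems are sharp. For every $\epsilon\in(0,1]$ there is an open manifold with $\Ric>0$ and $\vol B_r(p)\sim Cr^{2+\epsilon}$ whose fundamental group is the integral Heisenberg group (Example \ref{exmp:heis}). There is also a metric on $\R^3\times S^1$ with $\Ric>0$ and quadratic volume growth \cite[Remark 1.5]{NPZ1}.
\end{rem}

\begin{rem}
If $\RV(s)<s^2$ for a single $s>1$, then iteration gives $\vol B_r(p)=o(r^2)$. So Theorems \ref{main:abel} and \ref{main:finite} contain both results of \cite{NPZ2} quoted above. They answer all three parts of \cite[Question 1.4]{NPZ1} affirmatively. They also show that the example sought in \cite[Question 1.1]{NPZ2} does not exist, and that $\RV(s)=o(s^2)$ forces sublinear diameter growth unless $M=\R\times K$, which answers \cite[Question 1.3]{NPZ2}.
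\end{rem}

We do not know whether the exponent is optimal for finite generation alone.

\begin{quest}
Given $\epsilon>0$, is there an open manifold with $\Ric\ge0$ and $\vol B_r(p)=O(r^{2+\epsilon})$ whose fundamental group is not finitely generated?
\end{quest}

The proofs rest on three independent results. The first concerns an arbitrary order of growth. An asymptotic cone $(X,x)$ is called \emph{polar} if every point of $X$ lies on a ray from $x$, and $M$ is \emph{polar at infinity} if all its asymptotic cones are polar.

\begin{thm}[Dimension and polarity]\label{thm:dim}
Let $M$ be an open manifold with $\Ric\ge0$. Suppose that $r_i\to\infty$ and that $(r_i^{-1}M,p)$ converges to a space $(X,x)$ of rectifiable dimension $k$. Then\\
(1) $\liminf_{i\to\infty} r_i^{-k}\vol B_{r_i}(p)>0$;\\
(2) if $(X,x)$ is not polar, then $r_i^{-k}\vol B_{r_i}(p)\to\infty$.
\end{thm}

Part (1) solves \cite[Problem 1.1]{Ye2} for the rectifiable dimension. In that paper, Ye studied the problem for manifolds whose asymptotic cones are metric cones. Part (2), combined with Sormani's work \cite{Sor}, gives the finite generation in Theorem \ref{main:abel}. Virtual abelianness comes from the next result.

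\begin{thm}[Volume gap]\label{thm:gap}
Let $M^n$ be an open manifold with $\Ric\ge0$ that is polar at infinity. If $\pi_1(M)$ is not virtually abelian, then
$$\liminf_{r\to\infty}\frac{\log\vol B_r(p)}{\log r}\ge 2+\frac4n.$$
\end{thm}

By Example \ref{exmp:heis}, this bound is optimal up to $O(n^{-2})$. The closest earlier result is \cite{NPZ3}, where nilpotency is shown to force a lower bound on $n$ under sublinear diameter growth. As in that paper, we rely on Pan's description of limit orbits \cite{Pan}. The third result gives the splitting in Theorem \ref{main:finite}.

\begin{thm}[Bochner theorem]\label{thm:bochner}
Let $M$ be an open manifold with $\Ric\ge0$ and
$$\liminf_{r\to\infty}\frac{\vol B_r(p)}{r^2}=0.$$
Then every class in $H^1(M;\R)$ is represented by a parallel $1$-form.
\end{thm}

The approach of \cite{NPZ2,NPZ3} is to recover a weighted Riemannian metric on limit spaces of cohomogeneity one, and this is where the diameter assumption enters. Our main estimates take place on the manifold itself. Theorems \ref{thm:dim} and \ref{thm:gap} use the entropy of the heat kernel. Heat kernel methods were recently applied to volume growth under positive scalar curvature \cite{Ge,KZ} and to regular sets of limit spaces \cite{Ren}. Theorem \ref{thm:bochner} uses the minimal surface equation. The idea of studying $H^1(M)$ through minimal hypersurfaces in this setting goes back to Anderson \cite{And}.

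\smallskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:pre} lists the known results that we use. Sections \ref{sec:dim}, \ref{sec:gap}, and \ref{sec:bochner} prove Theorems \ref{thm:dim}, \ref{thm:gap}, and \ref{thm:bochner}, respectively. Section \ref{sec:pi1} deduces Theorems \ref{main:abel} and \ref{main:finite} and gives the example.

\section{Preliminaries}\label{sec:pre}

Throughout, $(M^n,p)$ is a connected open manifold with $\Ric\ge0$, and $(\tM,\tilde p)$ is its universal cover. We write $V(x,r)=\vol B_r(x)$ and $V(r)=V(p,r)$. Positive constants $c,C$ may change from line to line. The Bishop--Gromov inequality and the argument of Calabi and Yau \cite{Yau} give
\begin{equation}\label{eq:vol}
(r/R)^n\le \frac{V(x,r)}{V(x,R)}\le C(n)\,\frac rR,\qquad 0<r\le R.
\end{equation}

\subsection{The heat kernel}

Let $H_t(x,y)$ be the kernel of $P_t=e^{t\Delta}$. The Li--Yau estimates \cite{LY} state that
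\begin{equation}\label{eq:LY}
\frac{c(n)}{V(x,\sqrt t)}e^{-d(x,y)^2/3t}\le H_t(x,y)\le\frac{C(n)}{V(x,\sqrt t)}e^{-d(x,y)^2/5t}.
\end{equation}
The upper bound also holds for $\sqrt t\,|\nabla H_t|$ and $t|\partial_tH_t|$. By \eqref{eq:LY}, the entropy satisfies
\begin{equation}\label{eq:nash}
\cN(x,t):=-\int H_t(x,\cdot)\log H_t(x,\cdot)=\log V(x,\sqrt t)+O(1),
\end{equation}
with an error bounded in terms of $n$. We use three inequalities with their sharp constants.

\noindent$\bullet$ \emph{The integrated maximum principle} \cite{Dav,Gri}. If $\zeta$ is Lipschitz and $s>0$, then
\begin{equation}\label{eq:IMP}
\int (P_sf)^2e^{\zeta}\le\int f^2e^{\zeta^{[s]}},\qquad\text{where }\ \zeta^{[s]}(y)=\sup_{y'}\Big\{\zeta(y')-\frac{d(y,y')^2}{2s}\Big\}.
\end{equation}
This is the usual statement for the weight $\xi_\tau=\zeta^{[s-\tau]}$, which solves $\partial_\tau\xi+\frac12|\nabla\xi|^2=0$ almost everywhere.

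\noindent$\bullet$ \emph{The log-Harnack inequality} \cite{BGL,Wang}, in its relative entropy form:
\begin{equation}\label{eq:logH}
\int H_t(a,\cdot)\log\frac{H_t(a,\cdot)}{H_t(x,\cdot)}\le\frac{d(a,x)^2}{4t}.
\end{equation}

\noindent$\bullet$ \emph{The Bakry--Ledoux inequality} \cite{BL}:
\begin{equation}\label{eq:BL}
|\nabla P_tf|^2+\frac{2t}{n}(\Delta P_tf)^2\le P_t|\nabla f|^2.
\end{equation}
By cutting off and using the Gaussian bounds, \eqref{eq:BL} holds for every locally Lipschitz $f$ whose gradient has polynomial growth.

\subsection{Asymptotic cones}\label{subsec:cones}

An asymptotic cone $(X,x)$ of $M$ is a pointed Gromov--Hausdorff limit of $(r_i^{-1}M,p)$ with $r_i\to\infty$. Along a subsequence, the measures $\vol/V(r_i)$ converge to a measure $\meas$ on $X$. The splitting theorem holds on $X$ \cite{CC1}. By \cite{CN}, $\mathrm{Isom}(X)$ is a Lie group, and there is an integer $k$, the rectifiable dimension, such that $\meas$-almost every point is $k$-regular, meaning that all its tangent cones are $\R^k$. If $k=1$, then $X$ is a line or a ray \cite{KL}.

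A harmonic map $u:B_{4\rho}(q)\to\R^k$ is \emph{$\delta$-splitting} if its Gram matrix $\Gram=(\langle\nabla u_j,\nabla u_l\rangle)$ satisfies
$$\fint_{B_{4\rho}(q)}\big(|\Gram-\mathrm{Id}|+\rho|\nabla \Gram|\big)\le\delta.$$
We need two standard facts \cite{CC1,CC3,BPS}.\\
(S1) Let $\delta>0$, and let $q_i\in r_i^{-1}M$ converge to a $k$-regular point. Then there is $\rho>0$ such that $B_{4\rho}(q_i)\subseteq r_i^{-1}M$ carries a $\delta$-splitting map to $\R^k$ for all large $i$.\\
(S2) For $\meas$-almost every $a\in X$, there is a harmonic map $u$ from a neighborhood of $a$ to $\R^k$ such that $|u(y)-u(a)|\ge\frac12d(y,a)$ for all $y$ near $a$.\\
To obtain (S2), take a splitting map on $X$ and a $k$-regular point $a$ at which the maximal function of $|\Gram-\mathrm{Id}|$ is small. Every blow-up of $u$ at $a$ is then linear and almost orthogonal.

\subsection{Limit orbits}

For $\gamma\in\pi_1(M)$ we write $|\gamma|=d(\tilde p,\gamma\tilde p)$. If $M$ is polar at infinity, then its escape rate is less than $1/2$ \cite[Proposition 3.2]{NPZ1}. Hence \cite{Sor} and \cite[Proposition C(1)]{Pan} give the following.

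\begin{thm}\label{thm:pan}
Suppose that $M$ is polar at infinity.\\
(1) $\pi_1(M)$ is finitely generated. Thus, by \cite{Mil,Gro}, it has a torsion-free nilpotent subgroup $\Gamma$ of finite index.\\
(2) Let $z\ne e$ belong to the last nontrivial term of the lower central series of $\Gamma$. If $r_i\to\infty$ and $(r_i^{-1}\tM,\tilde p,\langle z\rangle)$ converges equivariantly to $(Y,y,G)$, then the orbit $Gy$ is homeomorphic to $\R$.
\end{thm}

In (2), the abelian Lie group $G/G_y$ is isomorphic to $\R$. Consequently,
\begin{equation}\label{eq:nobounded}
\text{if $g\in G$ and $\{g^jy\}_{j\ge1}$ is bounded, then $gy=y$.}
\end{equation}

\section{Volume growth and asymptotic cones}\label{sec:dim}

We prove Theorem \ref{thm:dim} by estimating a weighted $L^2$ norm of the heat kernel from both sides. The upper bound involves the volume of a small ball at an arbitrary point. The lower bound involves only the volumes of balls at typical points, which splitting maps control.

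\subsection{A weighted norm of the heat kernel}

Fix $x\in M$ and $r>0$, and define
$$\xi_t(y)=\max_{0\le\lambda\le1/r}\big(2\lambda d(x,y)-2\lambda^2t\big),\qquad W_t=H_t(x,\cdot)^2e^{\xi_t},\qquad \cE(t)=\int_MW_t.$$
The function $\xi_t$ is $(2/r)$-Lipschitz, and it equals $d(x,\cdot)^2/2t$ on $\overline B_{2t/r}(x)$.

\begin{lem}\label{lem:upper}
We have $\xi_{t+s}^{[s]}\le\xi_t$. The function $\cE$ is non-increasing, and $\cE(r^2)\le C(n)/V(x,r)$.
\end{lem}

\begin{proof}
With $D=d(y,y')$, we have the identity
\begin{multline}\label{eq:square}
2\lambda d(x,y')-2\lambda^2(t+s)-\frac{D^2}{2s}\\
=\big(2\lambda d(x,y)-2\lambda^2t\big)-2\lambda\big(d(x,y)+D-d(x,y')\big)-\frac{(D-2\lambda s)^2}{2s}.
\end{multline}
This gives the first assertion, and the second then follows from \eqref{eq:IMP}. The third follows from $\xi_{r^2}\le2d(x,\cdot)/r$, \eqref{eq:vol}, and \eqref{eq:LY}.
\end{proof}

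\begin{lem}\label{lem:lower}
Let $t=rR$. Let $\chi\ge0$ be a Lipschitz function supported in $\overline B_{2R}(x)$ with $\int\chi=1$. Then
$$\log\int\chi P_tW_t\ge-2\int\chi(a)\log V(a,\sqrt t)\di a-2R\int|\nabla\chi|-C(n).$$
\end{lem}

\begin{proof}
For $a$ in the support of $\chi$, the right side of \eqref{eq:logH} equals $\xi_t(a)/2$. So Jensen's inequality and \eqref{eq:logH} give
$$\log P_tW_t(a)\ge P_t(\log W_t)(a)\ge-2\cN(a,t)+P_t\xi_t(a)-\xi_t(a).$$
By \eqref{eq:BL} we have $|\nabla P_s\xi_t|\le2/r$. Thus
$$\int\chi\,(P_t\xi_t-\xi_t)=-\int_0^t\!\int\langle\nabla\chi,\nabla P_s\xi_t\rangle\di s\ge-2R\int|\nabla\chi|.$$
Now integrate the first inequality against $\chi$, and use \eqref{eq:nash} and Jensen's inequality once more.
\end{proof}

Note that $\int\chi P_tW_t\le\|\chi\|_\infty\cE(t)$. For $r\le R$, the two lemmas therefore combine to
\begin{equation}\label{eq:three}
\log V(x,r)\le2\int\chi(a)\log V(a,\sqrt{rR})\di a+\log\|\chi\|_\infty+2R\int|\nabla\chi|+C(n).
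\end{equation}

\subsection{A Bishop inequality in the collapsed dimension}

\begin{prop}\label{prop:bishop}
There is $\delta(n)>0$ with the following property. If $B_4(q)\subseteq M$ carries a $\delta$-splitting map $u$ to $\R^k$, and $R\ge2$, then
$$V(x,r)\le C(n,R)\,r^k\,V(q,1)\qquad\text{for all }x\in B_R(q)\text{ and }0<r\le R.$$
\end{prop}

\begin{proof}
Let $\chi$ be the multiple of $(1-d(q,\cdot))_+$ with integral $1$. Then $\|\chi\|_\infty\le C/V(q,1)$ and $\int|\nabla\chi|\le C$. Call $a\in B_1(q)$ \emph{good} if
$$\fint_{B_s(a)}\big(|\Gram-\mathrm{Id}|+|\nabla\Gram|\big)\le\frac12\qquad\text{for all }s\le2.$$
By the maximal inequality, we can choose $\delta(n)$ so that the integral of $\chi$ over the remaining points is at most $1/4$.

\textbf{Claim.} If $a$ is good and $s\le1$, then $V(a,s)\le C(n)s^kV(a,1)$.

Let $\overline\Gram$ be the average of $\Gram$ on $B_{2s}(a)$. Put $v=\overline\Gram^{-1/2}(u-u(a))$, and let $\Gram'$ be the Gram matrix of $v$. The Poincar\'e inequality gives $\fint_{B_{2s}(a)}|\Gram'-\mathrm{Id}|\le Cs$. For a unit vector $e\in\R^k$, the function $(|\nabla\langle e,v\rangle|^2-1)_+$ is subharmonic by Bochner's formula. By the mean value inequality \cite{LS}, it is at most $Cs$ on $B_s(a)$. So the operator norm of $dv$ is at most $(1+Cs)^{1/2}$ on this ball, and hence $\frac12|\nabla|v|^2|\le(1+Cs)s$ there. Since $\frac12\Delta|v|^2=\tr\Gram'$, the divergence theorem gives
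$$(k-Cs)V(a,s)\le(1+Cs)\,s\,\partial_sV(a,s)$$
for almost every $s$. Thus $\partial_s\log V(a,s)\ge k/s-C$, and integration proves the claim.

For $0<r\le R$, set
$$\Theta(r)=\sup_{x\in B_R(q)}\log^+\frac{V(x,r)}{r^kV(q,1)}.$$
By \eqref{eq:vol}, $\Theta\le C(n,R)$ on $[1,R]$. With $s=\sqrt{rR}$, inequality \eqref{eq:three} reads
$$\log\frac{V(x,r)}{r^kV(q,1)}\le2\int\chi(a)\log\frac{V(a,s)}{s^kV(q,1)}\di a+C(n,R).$$
At good points the logarithm under the integral is at most $C(n,R)$, and elsewhere it is at most $\Theta(s)$. Hence
$$\Theta(r)\le C(n,R)+\tfrac12\Theta(\sqrt{rR}).$$
The iterates of $r\mapsto\sqrt{rR}$ reach $[1,R]$ after finitely many steps. Summing the geometric series bounds $\Theta$ in terms of $n$ and $R$.
\end{proof}

\subsection{Dimension and polarity of asymptotic cones}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
(1) We apply (S1) and then Proposition \ref{prop:bishop}, rescaled by $\rho r_i$. This gives a constant $C$ such that, for all large $i$,
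\begin{equation}\label{eq:bishop}
V(a,r)\le C(r/r_i)^kV(r_i)\qquad\text{for }a\in B_{2r_i}(p),\ 0<r\le r_i.
\end{equation}
Take $a=p$ and $r=1$.

(2) Suppose that $x'\in X$ lies on no ray from $x$. After multiplying all $r_i$ by a constant, we may assume $d(x,x')=1$. Since $X$ is proper, there is $\kappa>1$ such that $x'$ lies on no segment of length $\kappa$ starting at $x$.

We define $\xi_t$, $W_t$, and $\cE$ on $M$ with center $p$ and $r=1$. We define $\xi_t$ on $X$ by the same formula with center $x$. On $X$ we have
$$\xi_\kappa^{[\kappa-1]}(x')<\xi_1(x').$$
Indeed, the supremum on the left is attained at some pair $(\lambda,y')$. By \eqref{eq:square}, equality would force $\lambda=1/2$, $d(x',y')=\kappa-1$, and $d(x,y')=\kappa$, contrary to the choice of $\kappa$.

Both sides of this strict inequality are homogeneous of degree one when distance and time are scaled by the same factor. They are also continuous under Gromov--Hausdorff convergence, since the supremum can be restricted to a bounded set. Write $t=r_i$ and choose $q_i\to x'$. We obtain $\eta\in(0,1/2)$ such that
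$$\xi_{\kappa t}^{[(\kappa-1)t]}\le\xi_t-\eta t\qquad\text{on }U_i=B_{2\eta t}(q_i)\subseteq M$$
for all large $i$. By \eqref{eq:IMP} and Lemma \ref{lem:upper},
$$(1-e^{-\eta t})\int_{U_i}W_t\le\cE(t)-\cE(\kappa t).$$
The right side tends to $0$, because $\cE$ has a finite limit at infinity.

Let $\chi$ be the multiple of $(\eta t-d(q_i,\cdot))_+$ with integral $1$. Then $\|\chi\|_\infty\le C/V(t)$ and $t\int|\nabla\chi|\le C$. We have $P_t\chi\le\|\chi\|_\infty$ everywhere. Since $\eta t/\sqrt t\to\infty$, \eqref{eq:LY} gives $P_t\chi\le o(1)\|\chi\|_\infty$ uniformly outside $U_i$. Hence
$$\int\chi P_tW_t=\int W_tP_t\chi=\frac{o(1)}{V(t)}.$$
On the other hand, Lemma \ref{lem:lower} with $R=t$ and \eqref{eq:bishop} with radius $\sqrt t$ give
$$\int\chi P_tW_t\ge \frac{c\,t^k}{V(t)^2}.$$
Therefore $V(r_i)/r_i^k\to\infty$.
\end{proof}

\begin{cor}\label{cor:polar}
(1) If $V(r)=O(r^2)$, then $M$ is polar at infinity.\\
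(2) If $V(r)=o(r^2)$, then $M$ has sublinear diameter growth or is isometric to $\R\times K$ with $K$ closed.
\end{cor}

\begin{proof}
By Theorem \ref{thm:dim}, asymptotic cones of rectifiable dimension at least $2$ are polar in case (1), and do not exist in case (2). Every other cone is $(\R,0)$ or $([0,\infty),b)$ with $b\ge0$. If some $b>0$ occurs, then $(\R,0)$ occurs as well, by rescaling. If the only cone is $([0,\infty),0)$, then $M$ has sublinear diameter growth. So it suffices to show that $M=\R\times K$ whenever $(r_i^{-1}M,p)\to(\R,0)$ for some $r_i\to\infty$; compare \cite[Proposition 3.3]{Ye1}.

Let $\sigma_i$ be segments whose endpoints converge to $\pm1$. Let $s_i$ be the largest $s\in[0,r_i/2]$ such that $\overline B_s(p)$ contains a point at distance at least $s/2$ from $\sigma_i$. Then $s_i=o(r_i)$, and $d(p,\sigma_i)\le s_i$ for large $i$.

Suppose that $s_i\to\infty$. Then $(s_i^{-1}M,p,\sigma_i)$ subconverges to a cone $(X,x)$ with a line $\sigma$, and $X=\R\times Z$. Some point has distance at least $1/2$ from $\sigma$, so $Z$ is not a point. For every $s>1$, the ball $B_s(x)$ lies within distance $s/2$ of $\sigma$, so $Z$ is bounded. Such a product has dimension at least $2$ and is not polar, a contradiction.

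Hence a subsequence of $\sigma_i$ converges to a line in $M$, and $M=\R\times K$. The factor $K$ is compact because $\R$ is an asymptotic cone.
\end{proof}

\section{Nilpotency and volume growth}\label{sec:gap}

\subsection{Setting and an outline}

In this section we prove Theorem \ref{thm:gap}. Take $\Gamma$ and $z$ as in Theorem \ref{thm:pan}. Passing to $\tM/\Gamma$ changes $V(r)$ by a bounded factor, so we assume $M=\tM/\Gamma$. Then $z$ is central in $\pi_1(M)$. Since $\Gamma$ has step at least $2$, the word length of $z^m$ is $O(\sqrt{|m|})$, and hence $|z^m|\le C\sqrt{|m|}$; see \cite[Section 2.2]{Pan}. For $T\ge1$ we set
\begin{equation}\label{eq:N}
N(T)=\min\{m\ge1:\ |z^m|\ge\sqrt T\},\qquad\text{so that }N(T)\ge cT.
\end{equation}
We put $\beta=\liminf_{r\to\infty}\log V(r)/\log r$. Constants in this section may depend on $M$ and $z$.

For motivation, consider the halfplane with metric $\di r^2+r^{-2\alpha}\di v^2$ and measure $r^{\beta-1}\di r\di v$. The radial curvature inequality of \cite[Section 3.6]{NPZ2} reads $\beta-1\ge\alpha^2$, and it is strict in finite dimension. The bound in \eqref{eq:N} corresponds to $\alpha\ge1$. We prove a substitute for the radial inequality that needs no symmetry.

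\noindent\textbf{Step 1.} We show that, at typical points and small scales, the displacement by powers of $z$ grows almost linearly (Section \ref{subsec:orbit}).

\noindent\textbf{Step 2.} We define two entropies, one for the base and one for the direction of $z$, and estimate them (Section \ref{subsec:entropy}).

\noindent\textbf{Step 3.} We derive a differential inequality for these entropies (Section \ref{subsec:diff}) and average it over scales (Section \ref{subsec:gapproof}).

\subsection{Orbits of the central element}\label{subsec:orbit}

The first lemma uses rescaling arguments of the kind found in \cite{Pan}.

\begin{lem}\label{lem:N}
For all $T\ge1$ and $m\in\Z$,
$$N(4T)\le CN(T),\qquad |m|\le CN(T)\big(1+|z^m|/\sqrt T\big)^C.$$
\end{lem}

\begin{proof}
Suppose that $N(4T_i)/N(T_i)\to\infty$. Then $T_i\to\infty$. At the scale $\sqrt{T_i}$, the elements $z^{N(T_i)}$ subconverge to some $g$ with $d(gy,y)=1$ and $d(g^jy,y)\le2$ for all $j\ge1$. This contradicts \eqref{eq:nobounded}.

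Next let $D(m)=\max_{0\le l\le m}|z^l|$. We claim that $D(m)\le C|z^m|$ for $m\ge1$. Otherwise there are $m_i\to\infty$ with $|z^{m_i}|=o(D(m_i))$. Choose $0\le l_i\le m_i$ with $|z^{l_i}|=D(m_i)$. Division by $m_i$ with remainder gives $|z^{jl_i}|\le j|z^{m_i}|+D(m_i)$. At the scale $D(m_i)$, a limit of $z^{l_i}$ again contradicts \eqref{eq:nobounded}. This proves the claim. Hence $|m|<N(T')$ whenever $\sqrt{T'}>C|z^m|$, and the second inequality follows by iterating the first.
\end{proof}

For $a\in\tM$ and $\epsilon,\delta\in(0,1]$, consider the finite set of integers
$$J=J_{\epsilon,\delta}(a,T)=\{m+l:\ m,l\in\Z,\ d(a,z^ma)\le\sqrt{\epsilon T},\ |l|\le\delta N(T)\}.$$
Since $z$ is central, $J$ depends only on the image of $a$ in $M$. Define
$$F_{\epsilon,\delta}(T)=\int_M\log^+\frac{N(T)}{\#J_{\epsilon,\delta}(a,T)}\,H_T(p,a)\di a.$$

\begin{lem}\label{lem:F}
(1) $F_{\epsilon,\delta}(T)\le\frac n2|\log\epsilon|+C$, with $C$ independent of $\epsilon$, $\delta$, and $T$.\\
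(2) Every sequence $T_i\to\infty$ has a subsequence along which
$$\limsup_{\epsilon\to0}\ \sup_\delta\ \limsup_{i\to\infty}\frac{F_{\epsilon,\delta}(T_i)}{|\log\epsilon|}\le\frac12.$$
\end{lem}

\begin{proof}
(1) Choose the lift $a$ nearest to $\tilde p$, and put $\rho=d(a,\tilde p)/\sqrt T$. The points $z^ma$ with $0\le m<N(T)$ lie in the ball of radius $(1+\rho)\sqrt T$ about $\tilde p$. This ball is covered by at most $C(1+\rho)^n\epsilon^{-n/2}$ balls of radius $\sqrt{\epsilon T}/2$. If $z^ma$ and $z^{m'}a$ lie in the same small ball, then $m-m'\in J$. Hence
\begin{equation}\label{eq:pigeon}
\log^+\big(N(T)/\#J\big)\le\tfrac n2|\log\epsilon|+n\log(1+\rho)+C.
\end{equation}
Now integrate, using \eqref{eq:LY}.

(2) Write $N_i=N(T_i)$. Let $m\in\Z$ act on $T_i^{-1/2}\tM\times\R$ by $z^m$ on the first factor and by translation by $m/N_i$ on the second. Along a subsequence, $(T_i^{-1/2}\tM,\tilde p)$ converges to a measured cone $(Y,y,\meas)$, and these actions converge to a closed subgroup of the Lie group $\mathrm{Isom}(Y)\times\R$. This subgroup projects onto $\R$, because $|z^m|<\sqrt{T_i}$ for $|m|<N_i$. It therefore contains a one-parameter subgroup of the form $t\mapsto(g_t,t)$. Each $g_t$ preserves $\meas$.

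\textbf{Claim.} For $\meas$-almost every $a\in Y$ and every $\theta<1$, we have $d(g_ta,a)=O(|t|^\theta)$ as $t\to0$.

Take $u$ as in (S2), and let $\tau_t=u\circ g_t-u$. On a fixed ball about $a$, these maps are harmonic and tend uniformly to $0$ as $t\to0$. By the gradient estimate for harmonic functions \cite{Jiang}, their Lipschitz constants on a smaller ball tend to $0$. Since $d(g_ta,a)\le2|\tau_t(a)|$, we get
$$|\tau_{2t}(a)|=|\tau_t(g_ta)+\tau_t(a)|\ge(2-o(1))|\tau_t(a)|.$$
Dyadic iteration proves the claim.

Fix $\eta>0$ and $\Lambda\ge1$, and consider the open set
$$U_\epsilon=\{a\in Y:\ d(g_ta,a)<\sqrt\epsilon\ \text{ whenever }|t|\le\epsilon^{1/2+\eta}\}.$$
By the claim, $\mu_\epsilon:=\meas(\overline B_{3\Lambda}(y)\setminus U_\epsilon)\to0$ as $\epsilon\to0$.

Fix $\epsilon$ and $\delta$, and suppose that $a_i\to a\in U_\epsilon$. For each $t$ in a finite $(\delta/2)$-net of $[-\epsilon^{1/2+\eta},\epsilon^{1/2+\eta}]$, there are integers $m_i$ with $z^{m_i}\to g_t$ and $m_i/N_i\to t$. Hence, for large $i$, the set $J_{\epsilon,\delta}(a_i,T_i)$ contains every integer of absolute value at most $\epsilon^{1/2+\eta}N_i$.

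Put $R=\Lambda\sqrt{T_i}$. Let $A_i\subseteq B_R(p)$ be the set where $\#J<\epsilon^{1/2+\eta}N_i$, and let $\widetilde A_i$ be its preimage in $B_{3R}(\tilde p)$. We have just shown that all limit points of $\widetilde A_i$ lie in the compact set $\overline B_{3\Lambda}(y)\setminus U_\epsilon$. To return to $M$, we use the covering argument of \cite{KW}. Let $\nu=\#\{\gamma\in\Gamma:|\gamma|\le2R\}$. Translating the Dirichlet domain at $\tilde p$ gives $\nu\vol A_i\le\vol\widetilde A_i$ and $\nu V(R)\ge\vol B_R(\tilde p)$. Therefore
$$\limsup_{i\to\infty}\int_{A_i}H_{T_i}(p,\cdot)\le C\Lambda^n\limsup_{i\to\infty}\frac{\vol\widetilde A_i}{\vol B_R(\tilde p)}\le C\Lambda^n\mu_\epsilon.$$
Using \eqref{eq:pigeon} on $A_i$ and outside $B_R(p)$, we obtain for every $\delta$
$$\limsup_{i\to\infty}F_{\epsilon,\delta}(T_i)\le(\tfrac12+\eta)|\log\epsilon|+C(|\log\epsilon|+\Lambda)(\Lambda^n\mu_\epsilon+e^{-\Lambda}).$$
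Divide by $|\log\epsilon|$, and let $\epsilon\to0$, $\Lambda\to\infty$, and $\eta\to0$, in this order.
\end{proof}

\begin{lem}\label{lem:average}
There is a sequence $T_j\to\infty$ such that $\log V(\sqrt{T_j})/\log\sqrt{T_j}\to\beta$ and
$$\limsup_{\epsilon\to0}\ \sup_\delta\ \lim_{j\to\infty}\frac1{\log T_j}\int_1^{T_j}\frac{F_{\epsilon,\delta}(T)}{|\log\epsilon|}\frac{\di T}T\le\frac12,$$
where $\epsilon$ and $\delta$ range over $\{2^{-l}:l\ge1\}$.
\end{lem}

\begin{proof}
Choose $T_j$ with the first property. By Lemma \ref{lem:F}(1), the map
$$T\mapsto\big(F_{\epsilon,\delta}(T)/|\log\epsilon|\big)_{\epsilon,\delta}$$
takes values in a countable product of copies of a compact interval. Push forward the probability measures $\di T/(T\log T_j)$ on $[1,T_j]$ by this map, and pass to a weakly convergent subsequence. Every point $(x_{\epsilon,\delta})$ in the support of the limit measure is a limit of values at times $T_i\to\infty$. By Lemma \ref{lem:F}(2), it satisfies $\limsup_{\epsilon\to0}\sup_\delta x_{\epsilon,\delta}\le1/2$. The reverse Fatou lemma completes the proof.
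\end{proof}

\subsection{Two entropies}\label{subsec:entropy}

Let $\tH$ be the heat kernel of $\tM$. We regard functions on $M$ as $\Gamma$-invariant functions on $\tM$. For a parameter $L\ge1$, let $q$ be the probability vector on $\Z$ proportional to $e^{-|m|/L}$. Define
$$Q_s(a,y)=\sum_{m\in\Z}q(m)\tH_s(z^ma,y),\qquad\overline Q_s(a,y)=\sum_{m\in\Z}\tH_s(z^ma,y).$$
The purpose of averaging by $q$ is to suppress rotational directions in the limits of $\langle z\rangle$. Both kernels are invariant under the diagonal action of $\Gamma$, and
\begin{equation}\label{eq:sums}
\sum_{l\in\Z}Q_s(a,z^ly)=\overline Q_s(a,y),\qquad\sum_{\gamma\in\Gamma}Q_s(a,\gamma y)=H_s(a,y).
\end{equation}
For a diagonally invariant function $f(a,y)$, we write
$$\E f=\int_MH_T(p,a)\int_{\tM}f(a,y)\,Q_s(a,y)\di y\di a.$$
We consider the three functions
$$f_0=\log H_{T+s}(p,y),\qquad f_1=\log\frac{H_s(a,y)}{H_{T+s}(p,y)},\qquad f_2=\log\frac{Q_s(a,y)}{\overline Q_s(a,y)},$$
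and we set
$$\cI(T,s)=\E f_1,\qquad\cS(T,s)=-\E f_2,\qquad\cN(T)=\cN(p,T).$$
Thus $\cI$ is the mutual information between the positions of Brownian motion on $M$ at times $T$ and $T+s$. The quantity $\cS$ is the conditional entropy of the sheet of $\tM\to\tM/\langle z\rangle$ that contains $y$.

\begin{lem}\label{lem:entropy}
Let $T\ge1$, $\epsilon,\delta\in(0,1]$, and $\delta N(T)\le L\le N(T)$. With $C$ independent of these parameters,\\
(1) $\frac12|\log\epsilon|-C\le\cI(T,\epsilon T)\le\frac n2|\log\epsilon|+C$;\\
(2) $\log N(T)-F_{\epsilon,\delta}(T)-C\le\cS(T,\epsilon T)\le\log N(T)+C$.
\end{lem}

\begin{proof}
Write $s=\epsilon T$ and $N=N(T)$.

(1) By \eqref{eq:vol}, \eqref{eq:LY}, and \eqref{eq:nash},
$$\cI=\cN(T+s)-\int_M\cN(a,s)H_T(p,a)\di a=\int_M\log\frac{V(a,\sqrt T)}{V(a,\sqrt s)}\,H_T(p,a)\di a+O(1).$$
Both bounds now follow from \eqref{eq:vol}.

(2) Let $j=m+l\in J$, with $m,l$ as in the definition of $J$. Since $|l|\le L$, we have $Q_s(z^ja,\cdot)\ge e^{-1}Q_s(z^ma,\cdot)$. The joint convexity of relative entropy and \eqref{eq:logH} on $\tM$ give
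$$\int Q_s(a,\cdot)\log\frac{Q_s(a,\cdot)}{Q_s(z^ja,\cdot)}\le1+\frac{d(a,z^ma)^2}{4s}\le\frac54.$$
Moreover,
$$\overline Q_s(a,\cdot)\ge\sum_{j\in J}Q_s(z^ja,\cdot)\ge\#J\prod_{j\in J}Q_s(z^ja,\cdot)^{1/\#J}.$$
Hence $\int Q_s\log(\overline Q_s/Q_s)\di y\ge\log\#J-5/4$, which gives the lower bound.

For the upper bound, let $\Omega$ be the Dirichlet domain of $\langle z\rangle$ at $a$, and define $\ell(y)\in\Z$ almost everywhere by $y\in z^{\ell(y)}\Omega$. The function
$$\frac{\overline Q_s(a,y)}{3N(1+|\ell(y)|/N)^2}$$
has integral at most $1$ over $\tM$. Jensen's inequality therefore gives
\begin{align*}
\int Q_s\log\frac{\overline Q_s}{Q_s}\di y&\le\log3N+2\int Q_s\log\Big(1+\frac{|\ell|}N\Big)\di y\\
&\le\log3N+2\sum_mq(m)\frac{|m|}N+2\int\tH_s(a,y)\log\Big(1+\frac{|\ell(y)|}N\Big)\di y.
\end{align*}
The sum is bounded because $L\le N$. Also $|z^{\ell(y)}|\le2d(a,y)+2d_M(a,p)$. By Lemma \ref{lem:N} and \eqref{eq:LY}, the last integral is at most $C+Cd_M(a,p)/\sqrt T$. It remains to integrate against $H_T(p,a)$.
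\end{proof}

\subsection{A differential inequality}\label{subsec:diff}

For $s=\epsilon T$, define
$$A=-2s\,\partial_s\cI,\qquad B=2s\,\partial_s\cS,\qquad\Xi=2T\cN'(T+s)-A+B,$$
and
$$\Phi_\epsilon(T)=4\,\cI(T,\epsilon T)+4\,\cS(T,\epsilon T)+\frac2\epsilon\big(\cN(T+\epsilon T)-\cN(T)\big).$$

\begin{prop}\label{prop:diff}
For fixed $L$ and $\epsilon$,
$$\Xi+2B-\frac{\Xi^2}n\ge T\,\Phi_\epsilon'(T).$$
\end{prop}

\begin{proof}
The kernels that appear in $f_0,f_1,f_2$ are positive solutions of the heat equation in $(y,s)$. They are bounded for $s$ away from $0$ and have Gaussian lower bounds. By Hamilton's gradient estimate \cite{Kot}, their logarithms and the gradients of these logarithms grow at most polynomially in $d_M(p,a)$ and $d(a,y)$. Together with the Gaussian upper bounds and the exponential decay of $q$, this justifies the differentiations and integrations by parts below. An unmarked $\nabla$ acts on $y$.

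\textbf{Step 1.} \emph{The gradients of $f_0,f_1,f_2$ are orthogonal for $\E$.}

By \eqref{eq:sums}, the sum of the $\langle z\rangle$-translates in $y$ of the vector field $Q_s\nabla f_2$ vanishes. So $\nabla f_2$ is orthogonal to every vector field that is $z$-invariant in $y$, in particular to $\nabla f_0$, $\nabla f_1$, and $\nabla\log\overline Q_s$. In the same way, $\nabla\log(Q_s/H_s)$ is orthogonal to the $\Gamma$-invariant fields $\nabla f_0$ and $\nabla f_1$. Finally, the semigroup property gives $\int_MH_T(p,a)H_s(a,y)\nabla f_1\di a=0$, so $\nabla f_1$ is orthogonal to $\nabla f_0$. These relations also give
$$\E\langle\nabla f_j,\nabla\log Q_s\rangle=\E|\nabla f_j|^2=:e_j,\qquad j=0,1,2.$$
The time derivative of the entropy $-\int v\log v$ of a solution $v$ of the heat equation is $\int|\nabla\log v|^2v$. Hence $e_0=\cN'(T+s)$, and
$$\partial_s\cI=e_0-\E|\nabla\log H_s|^2=-e_1,\qquad\partial_s\cS=\E|\nabla\log Q_s|^2-\E|\nabla\log\overline Q_s|^2=e_2.$$

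\textbf{Step 2.} \emph{The derivatives in $T$.}

Put
$$\cD f=\int_M\Big\langle\nabla_aH_T(p,a),\int_{\tM}f(a,y)\nabla_aQ_s(a,y)\di y\Big\rangle\di a.$$
Then $\cD f_0=-\int_M f_0\,\Delta H_{T+s}(p,\cdot)=e_0$. The kernels $Q_s$, $\overline Q_s$, and $H_s$ have total mass $1$ on $\tM$, $\tM/\langle z\rangle$, and $M$, respectively. It follows that $\int Q_s\nabla_af_j\di y=0$ for $j=1,2$, and that $\E\,\partial_Tf_1=0$. Using $\partial_TH_T=\Delta H_T$ and integrating by parts in $a$, we get
$$\partial_T\cI=-\cD f_1,\qquad\partial_T\cS=\cD f_2,$$
where $s$ is held fixed.

\textbf{Step 3.} \emph{The curvature inequality.}

Let $f=f_0-\epsilon f_1+\epsilon f_2$. For a fixed $a$, we apply \eqref{eq:BL} on $\tM$, at the point $a$, to the function $y\mapsto\sum_mq(m)f(a,z^my)$. With Jensen's inequality on the right side, this gives
$$\Big|\int f\,\nabla_aQ_s\di y\Big|^2+\frac{2s}n\Big(\int\langle\nabla f,\nabla Q_s\rangle\di y\Big)^2\le\int|\nabla f|^2Q_s\di y.$$
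In the first term we use $|v|^2\ge2\langle v,w\rangle-|w|^2$ with $w=\nabla_a\log H_T(p,a)$. We then integrate against $H_T(p,a)$, and apply the Cauchy--Schwarz inequality to the second term. The result is
$$2\cD f-\cN'(T)+\frac{2s}n\big(\E\langle\nabla f,\nabla\log Q_s\rangle\big)^2\le\E|\nabla f|^2.$$
By Steps 1 and 2, this reads
\begin{equation}\label{eq:diff}
\cN'(T)-e_0\ge2\epsilon\,\partial_T(\cI+\cS)-\epsilon^2(e_1+e_2)+\frac{2s}n(e_0-\epsilon e_1+\epsilon e_2)^2.
\end{equation}
Along $s=\epsilon T$ we have $A=2se_1$, $B=2se_2$, and
$$\partial_T(\cI+\cS)=\frac{d}{dT}(\cI+\cS)+\epsilon(e_1-e_2),\qquad
\cN'(T)-e_0=\epsilon e_0-\frac{d}{dT}\big(\cN(T+\epsilon T)-\cN(T)\big).$$
Substituting into \eqref{eq:diff} and multiplying by $2T/\epsilon$, we obtain
$$2Te_0\ge T\Phi_\epsilon'+A-3B+\Xi^2/n.$$
This is the assertion, since $2Te_0-A+3B=\Xi+2B$.
\end{proof}

\subsection{Proof of the volume gap}\label{subsec:gapproof}

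\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $T_j$ be as in Lemma \ref{lem:average}, and let $\eta\in(0,1/2)$. We will choose a small dyadic $\epsilon_0$, then a large $\Lambda$, and then a large $j$.

On each interval $\Lambda^i\le T\le\Lambda^{i+1}$, where $i\ge0$, we use the parameter $L=N(\Lambda^i)$. By Lemma \ref{lem:N}, there is a dyadic $\delta=\delta(\Lambda)$ such that $\delta N(T)\le L\le N(T)$ on all these intervals. Let $\langle\cdot\rangle$ denote the average over $(T,\epsilon)\in[1,T_j]\times[\epsilon_0,1]$ with respect to $\di T\di\epsilon/(T\epsilon)$.

For each $T$, Lemma \ref{lem:entropy} gives
\begin{align*}
\int_{\epsilon_0}^1A\,\frac{\di\epsilon}\epsilon&=2\,\cI(T,\epsilon_0T)-2\,\cI(T,T)\ge|\log\epsilon_0|-C,\\
\int_{\epsilon_0}^1B\,\frac{\di\epsilon}\epsilon&=2\,\cS(T,T)-2\,\cS(T,\epsilon_0T)\le2F_{\epsilon_0,\delta}(T)+C.
\end{align*}
By Lemma \ref{lem:average}, we can fix $\epsilon_0$ so that, for every $\Lambda$ and all large $j$,
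$$\langle A\rangle\ge1-\eta,\qquad\langle B\rangle\le1+\eta.$$
Integrating in $T$ and using \eqref{eq:nash}, we also have $\langle2T\cN'(T+\epsilon T)\rangle\le\beta+\eta$ for large $j$. Thus $x=\langle\Xi\rangle$ satisfies
$$x\le\beta+3\eta.$$

By Lemmas \ref{lem:F}(1) and \ref{lem:entropy}, together with \eqref{eq:vol} and \eqref{eq:nash},
$$|\Phi_\epsilon(T)-4\log N(T)|\le C(\epsilon_0)\qquad\text{for }\epsilon\in[\epsilon_0,1].$$
This constant does not depend on $\Lambda$. We integrate $\Phi_\epsilon'$ over each interval on which $L$ is constant, and add the results. This gives
$$\langle T\Phi_\epsilon'\rangle\ge\frac{4\log(N(T_j)/N(1))}{\log T_j}-2C(\epsilon_0)\Big(\frac1{\log\Lambda}+\frac1{\log T_j}\Big).$$
By \eqref{eq:N}, the right side is at least $4-\eta$ when $\Lambda$ and then $j$ are large.

We now average Proposition \ref{prop:diff} and use $\langle\Xi^2\rangle\ge x^2$. This yields
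$$x\ge2-3\eta+\frac{x^2}n.$$
In particular $x\ge2-3\eta$, and so $\beta+3\eta\ge2-3\eta+(2-3\eta)^2/n$. Letting $\eta\to0$ proves the theorem.
\end{proof}

\section{Parallel $1$-forms}\label{sec:bochner}

In this section we identify $1$-forms with vector fields. The exponent $2$ in Theorem \ref{thm:bochner} comes from the following lemma.

\begin{lem}\label{lem:divdiv}
For every $R>0$ there is $\varphi\in C_c^\infty(B_R(p))$, with $\varphi\ge0$ and $\varphi=1$ on $B_{R/2}(p)$, such that $\int|\Hess\varphi|\le C(n)V(R)/R^2$. If $X$ is a smooth vector field on $B_R(p)$ with $\dv X=0$, then
$$\int\varphi\,\tr(\nabla X\circ\nabla X)\le\int|\Hess\varphi|\,|X|^2.$$
\end{lem}

\begin{proof}
Take the cutoff function of \cite[Theorem 6.33]{CC1}, which has $|\Delta\varphi|\le C/R^2$. Bochner's formula gives $\int|\Hess\varphi|^2\le\int(\Delta\varphi)^2$, and the first assertion follows by the Cauchy--Schwarz inequality. When $\dv X=0$, we have the classical identity
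$$\dv(\nabla_XX)=\Ric(X,X)+\tr(\nabla X\circ\nabla X).$$
Two integrations by parts give $\int\varphi\dv(\nabla_XX)=\int\Hess\varphi(X,X)$.
\end{proof}

We apply the lemma to the flux of a minimal graph, which is bounded and divergence free. A small quadratic term in the functional avoids regularity issues.

\begin{proof}[Proof of Theorem \ref{thm:bochner}]
Let $\alpha$ be a smooth closed $1$-form. Choose $R_i\to\infty$ with $V(R_i)/R_i^2\to0$, and let $\varphi_i$ be the corresponding cutoff functions. Choose smooth bounded domains $\Omega_i\supseteq B_{R_i}(p)$.

\textbf{Step 1.} \emph{Approximate solutions.}

For $\lambda\in[0,1]$ and $\epsilon\in(0,1]$, we minimize
$$\int_{\Omega_i}\Big(\sqrt{1+|\omega|^2}+\frac\epsilon2|\omega|^2\Big)\qquad\text{over }\omega\in\lambda\alpha+dW^{1,2}(\Omega_i).$$
The integrand is smooth and uniformly convex in $\omega$, with bounded second derivatives. So the minimizer is unique, depends continuously on $\lambda$ in $L^2$, and is smooth in the interior by elliptic regularity. Comparison with $\lambda\alpha$ gives $\epsilon\int_{\Omega_i}|\omega|^2\le C_i$, with $C_i$ independent of $\lambda$ and $\epsilon$. We fix $\epsilon=\epsilon_i\to0$ such that $\epsilon_iC_i(1+\sup|\Hess\varphi_i|)\to0$.

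For $\lambda=0$ the minimizer is $0$. By continuity, there is $\lambda_i\in(0,1]$ whose minimizer $\omega_i$ satisfies
\begin{equation}\label{eq:normal}
\fint_{B_1(p)}w_i^{-2}\ge\frac12,\quad\text{with equality if }\lambda_i<1,\qquad\text{where }w_i=\sqrt{1+|\omega_i|^2}.
\end{equation}
We may assume $\lambda_i\to\lambda\in[0,1]$.

\textbf{Step 2.} \emph{A subsequence of $\omega_i$ converges almost everywhere to a parallel form.}

The Euler--Lagrange equation says that $X_i=(w_i^{-1}+\epsilon_i)\omega_i$ is divergence free. We have $\nabla X_i=S\circ\nabla\omega_i$, where the symmetric endomorphism $S\ge w_i^{-3}\,\mathrm{Id}$ is the Hessian of the integrand. Since $\omega_i$ is closed, $\nabla\omega_i$ is symmetric. Hence
$$\tr(\nabla X_i\circ\nabla X_i)=|S^{1/2}(\nabla\omega_i)S^{1/2}|^2\ge w_i^{-6}|\nabla\omega_i|^2.$$
Also $|X_i|^2\le2+2\epsilon_i^2|\omega_i|^2$. Lemma \ref{lem:divdiv} and the choice of $\epsilon_i$ give
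$$\int_{B_{R_i/2}(p)}w_i^{-6}|\nabla\omega_i|^2\to0.$$
The functions $w_i^{-2}$ and the forms $w_i^{-3}\omega_i$ are uniformly bounded, and their derivatives have norm at most $4w_i^{-3}|\nabla\omega_i|$. Along a subsequence, they converge almost everywhere to a constant and to a parallel form, respectively. By \eqref{eq:normal}, the constant is at least $1/2$. So $\omega_i$ converges almost everywhere to a parallel form $\omega$ with $|\omega|\le1$. Moreover, $|\omega|=1$ if $\lambda<1$.

\textbf{Step 3.} \emph{$[\omega]=\lambda[\alpha]$.}

Suppose not. Then the period of $\lambda\alpha-\omega$ along some $\gamma\in\pi_1(M)$ equals $2b>0$. Choose a ball $B\subseteq\tM$ and a smooth bounded connected domain $U\supseteq B\cup\gamma B$. Choose $\psi\in C_c^\infty(\tM)$ with $\psi\ge0$ and $\psi=1$ on $U$. For large $i$, the lift of $\omega_i-\omega$ has a primitive $v_i$ on a ball containing the support of $\psi$, and $v_i\circ\gamma-v_i\ge b$ on $B$. We normalize $v_i$ to have median $0$ on $B$, and set $\bar v_i=\min\{\max\{v_i,0\},b\}$. Then $\bar v_i=0$ on at least half of $B$, and $\bar v_i=b$ on at least half of $\gamma B$.

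The vector fields
$$Z_i=X_i-\big((1+|\omega|^2)^{-1/2}+\epsilon_i\big)\omega$$
are divergence free. They tend to $0$ in $L^1_{loc}$, by Step 2 and because $\int_{\Omega_i}|\epsilon_i\omega_i|^2\le\epsilon_iC_i\to0$. Therefore
$$\int\psi\langle Z_i,d\bar v_i\rangle=-\int\bar v_i\langle Z_i,d\psi\rangle\to0.$$
The function $\sqrt{1+|\cdot|^2}$ is convex, and it is uniformly convex on the ball of radius $2$. Since $|\omega|\le1$, this gives
$$\langle Z_i,d\bar v_i\rangle\ge c\min\{|d\bar v_i|,|d\bar v_i|^2\}\quad\text{almost everywhere}.$$
Hence $d\bar v_i\to0$ in $L^1(U)$. In view of the values of $\bar v_i$ on $B$ and $\gamma B$, this contradicts the Poincar\'e inequality on $U$.

\textbf{Step 4.} \emph{Conclusion.}

If $\lambda>0$, then $\omega/\lambda$ is a parallel representative of $[\alpha]$. If $\lambda=0$, then $\omega$ is an exact parallel form of length $1$, so $M=\R\times K$ isometrically. The factor $K$ is closed, since otherwise \eqref{eq:vol} for $K$ would give $V(r)\ge cr^2$ for large $r$. The assertion then follows from the classical Bochner theorem on $K$.
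\end{proof}

\section{Structure of fundamental groups}\label{sec:pi1}

\begin{proof}[Proof of Theorem \ref{main:abel}]
By Corollary \ref{cor:polar}(1), $M$ is polar at infinity. So $\pi_1(M)$ is finitely generated by Theorem \ref{thm:pan}(1), and it is virtually abelian by Theorem \ref{thm:gap}. Hence it has a finite index subgroup $\Z^k$. Since $M$ has at least linear volume growth, \cite[Theorem 1.1]{And} gives $k\le n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:finite}]
Part (1) is Corollary \ref{cor:polar}(2). By Theorem \ref{main:abel}, a finite cover of $M$ has fundamental group $\Z^k$, and its volume growth is also $o(r^2)$. By Theorem \ref{thm:bochner}, this cover carries $k$ linearly independent parallel $1$-forms. Their primitives on $\tM$ split off $\R^k$ isometrically. If $\Ric>0$ at a point, then $k=0$.
\end{proof}

We finish with the example announced in the introduction. It is Wei's construction \cite{Wei}, with exponents chosen to make the volume growth small; see \cite{NPZ3,Pan} for other choices.

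\begin{exmp}\label{exmp:heis}
Let $\epsilon\in(0,1]$, and let $m>(2+\epsilon)^2/\epsilon$ be an integer. Choose $\alpha>0$ so small that
$$\theta:=\epsilon-4\alpha-6\alpha^2-\frac{(2+\epsilon+4\alpha)^2}m>0.$$
Put $\mu=(2+\epsilon+4\alpha)/m\in(0,1)$, and choose $c>0$ with $c^2<2\alpha\epsilon$. Let $\mathrm{Nil}$ be the quotient of the real Heisenberg group by the integral one. On $\R^{m+1}\times\mathrm{Nil}$, consider the smooth complete metric
$$\di r^2+h^2g_{S^m}+f^2(\di x^2+\di y^2)+g^2(\di z-x\di y)^2,$$
where, with $w=1+r^2$,
$$h=rw^{(\mu-1)/2},\qquad f=w^{-\alpha/2},\qquad g=c\,w^{-(1+2\alpha)/2}.$$
Since $h^mf^2g\sim cr^{1+\epsilon}$, the volume grows like $r^{2+\epsilon}$. The diameter growth is sublinear, so the manifold is polar at infinity.

Let $e$ be a unit vector tangent to $S^m$, and let $e_1,e_2,e_3$ be the orthonormal frame on $\mathrm{Nil}$ dual to $f\di x$, $f\di y$, and $g(\di z-x\di y)$. The Ricci tensor is diagonal, with
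\begin{align*}
\Ric(\partial_r,\partial_r)&=\frac{3m(1-\mu)+1+4\alpha+\theta r^2}{w^2},\\
\Ric(e,e)&=(m-1)\frac{1-(h')^2}{h^2}-\frac{h''}h+(1+4\alpha)\frac{rh'}{wh},\\
\Ric(e_1,e_1)=\Ric(e_2,e_2)&=\alpha\,\frac{m+1+\epsilon r^2}{w^2}-\frac{c^2}{2w},\\
\Ric(e_3,e_3)&=(1+2\alpha)\frac{m+1+\epsilon r^2}{w^2}+\frac{c^2}{2w}.
\end{align*}
We have $0<h'\le1$ and $h''\le0$, so all these quantities are positive. The fundamental group is the integral Heisenberg group, and the dimension is $n=m+4$. For large $n$, the condition on $m$ allows $\epsilon=4/n+O(n^{-2})$, which matches Theorem \ref{thm:gap}.
\end{exmp}

\end{document}
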